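# Existence of size-minimizing surfaces, and uniqueness of tangent cones for two-dimensional soap films

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth closed embedded curve in $\mathbb R^n$, and more generally every integral cycle on a piecewise $C^{1,\alpha}$ wire frame, bounds an integral current of least size. The minimizer can be chosen with bounded multiplicity. We also prove that two-dimensional almost minimal sets in $\mathbb R^n$ with a Hölder gauge have a unique tangent cone at every point, in the interior and on the wire. Neither proof uses a classification of minimal cones.

## 1. Introduction

An integral 2-current with multiplicity $\theta$ has mass $\mathbf M=\int|\theta|\,d\mathcal H^2$ and size $\operatorname{Size}=\mathcal H^2(\{\theta\ne0\})$. Mass minimizers have no triple junctions. Size was introduced by Almgren [Alm] and studied by Morgan [Mo] because its minimizers do have the singularities of soap films. But a bound on size does not control multiplicities, so the Federer–Fleming compactness theorem does not apply. The existence of a size minimizer has remained open even for a smooth closed curve in $\mathbb R^3$; see [D3, Fa, FFL].

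The best previous existence results are the following.

* Morgan [Mo] treated smooth boundaries of codimension two lying on the boundary of a convex body.
* De Pauw and Hardt [DH] minimized functionals intermediate between size and mass.
* De Pauw [DP], for curves in $\mathbb R^3$, and Fang [Fa], in general, solved Reifenberg's problem [Re] with integer coefficients. This gives a compact set whose area is the infimum of the sizes [DP, FFL]. It was not known whether this set carries a current with the prescribed boundary.

A *wire* is a finite, possibly empty, union $\Gamma\subset\mathbb R^n$ of compact embedded $C^{1,\alpha}$ arcs, $0<\alpha\le1$. The arcs may meet only at endpoints, and they leave a common endpoint in distinct directions. The endpoints are called *corners*. Smooth knots and links are wires.

**Theorem A.** *Let $\beta$ be an integral 1-cycle supported in a wire $\Gamma\subset\mathbb R^n$. Among all integral 2-currents $T$ with $\partial T=\beta$ there is one of least size. It can be chosen with compact support and bounded multiplicity.*

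Write $|A|=\mathcal H^2(A)$ and $A_{p,r}=(A-p)/r$. Let $E$ be relatively closed in an open set $U$, of locally finite area, and equal to the support of $\mathcal H^2\llcorner E$. We call $E$ *almost minimal relative to $\Gamma$* if
$$|E\cap B|\le|\phi(E\cap B)|+C_0r^{2+\alpha}$$
for every ball $B\Subset U$ of radius $r\le1$ and every Lipschitz map $\phi$ that sends $\bar B$ into itself and is the identity on $\Gamma$ and outside $B$. If $C_0=0$ we call $E$ *minimal*. This class contains the almost minimal sets of [D1] and the sliding almost minimal sets of [D4] with gauge $Cr^\alpha$.

**Theorem B.** *Let $E$ be almost minimal relative to a wire, and let $p\in E$. There is a cone $\mathbf C$ such that $\mathcal H^2\llcorner E_{p,r}\to\mathcal H^2\llcorner\mathbf C$ as $r\to0$. The sets $(E\cup\Gamma)_{p,r}$ converge locally in Hausdorff distance.*

For interior points in $\mathbb R^3$ this is due to Taylor [Ta]. David [D1] proved biHölder regularity in $\mathbb R^n$ and asked whether tangent cones are unique. He later proved uniqueness under an additional "full length" hypothesis, in the interior [D2] and along a curve [D4]. In $\mathbb R^3$, De Lellis and Glaudo [DG] recently classified the minimal cones that contain a boundary line.

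**Outline.** Sections 3 and 4 prove an epiperimetric inequality for arbitrary spherical graphs, and deduce Theorem B. The use of Łojasiewicz's inequality there follows Simon [S1] and Engelstein, Spolaor and Velichkov [ESV].

For Theorem A we start from a Reifenberg minimizer. Its faces may accumulate at the wire, so their multiplicities must solve an infinite linear system. Sections 5–8 show that this system is a hierarchy of bounded depth, and that it therefore has a solution with finitely many values. The last step is inspired by the fact that graphs of bounded tree-depth retract onto subgraphs of bounded order [NO].

We do not treat currents of higher dimension, nor the homotopic ("sliding") Plateau problem.

## 2. Preliminaries

We use the following known facts about almost minimal sets, away from the wire.

**(F1)** They are rectifiable and locally Ahlfors regular. A sequence $E_j$ of them with constants $C_0\to0$ has a subsequence converging locally in Hausdorff distance to a minimal set $F$, and then $\mathcal H^2\llcorner E_j\to\mathcal H^2\llcorner F$ [D1, §2 and Lemmas 3.3, 3.12, 4.7].

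**(F2)** At each point the limit of $r^{-2}|E\cap B_r(p)|$ is $\pi$, $3\pi/2$, or larger. The point is accordingly called a *P-point*, a *Y-point* or a *T-point*. The T-points are locally finite [D1, §16]. Near a P-point or a Y-point, $E$ is the image under a $C^1$ diffeomorphism of a plane or of the cone $\mathbb Y$, which consists of three half-planes at $120^\circ$ [D2, Theorem 1.15 and §14].

**(F3)** Minimal sets are stationary varifolds and are smooth near P-points. Suppose minimal sets $E_j$ converge to $F$. Near a P-point of $F$ the convergence is smooth, with one sheet [All]. Near a Y-point of $F$ there is a fixed ball in which $E_j$, for large $j$, has no T-points and is the image of $\mathbb Y$ under a homeomorphism close to an isometry [D1, Lemma 16.51 and (16.33)]. There $E_j$ consists of three sheets, which converge to those of $F$, joined along a curve of Y-points.

**Charts.** Fix small $r_0,c_0>0$ and put

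* $R_p=r_0$ if $p$ is a corner;
* $R_p=\min(r_0,c_0\operatorname{dist}(p,\text{corners}))$ at other points of $\Gamma$;
* $R_p=\min(r_0,\operatorname{dist}(p,\Gamma))$ if $p\notin\Gamma$.

In $B_{R_p}(p)$ the wire consists of branches $\rho\mapsto p+\rho e_i(\rho)$, with $|e_i|=1$ and $|e_i(\rho)-e_i(0)|+\rho|e_i'(\rho)|\le C\rho^\alpha$. Let $\Pi_p=\{e_i(0)\}$, and let $L_p$ be the cone over $\Pi_p$. Up to rotation there are finitely many sets $\Pi_p$.

Take bump functions $\chi_i$ on the sphere with disjoint supports and $\chi_i(e_i(0))=1$. Set
$$\Psi_p(\rho\xi)=p+\rho\zeta/|\zeta|,\qquad \zeta=\xi+\textstyle\sum_i\chi_i(\xi)(e_i(\rho)-e_i(0)).$$
This chart maps spheres about $0$ to spheres about $p$ of the same radius, maps $L_p$ to $\Gamma$, and is $(1+Cr^\alpha)$-bilipschitz on $B_r$.

## 3. A filling inequality for spherical graphs

Fix a finite set $\Pi\subset S^{n-1}$ of *pins*. A *net* is a set $\Pi\subset\gamma\subset S^{n-1}$ that is a finite union of points and embedded $C^1$ arcs, the arcs meeting only at endpoints and in distinct directions. Its length is $\ell(\gamma)$.

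Let $\hat\gamma=\gamma\cup\bigcup_{q\in\Pi}[0,q]$. Define $\operatorname{Fill}(\gamma)$ as the infimum of the areas of the images of Lipschitz homotopies in $\bar B_1$ from the inclusion of $\hat\gamma$ to a constant map. The cone shows that
$$\Delta(\gamma):=\tfrac12\ell(\gamma)-\operatorname{Fill}(\gamma)\ge0 .$$
We use the same notation for Lipschitz maps from a finite graph to the sphere that send marked vertices to the pins.

**Proposition 3.1.** *For each $\Lambda$ there are a finite set $\mathcal V\subset\mathbb R$ and constants $c>0$, $\sigma\in(0,1]$ such that every net with $\ell(\gamma)\le\Lambda$ satisfies*
$$\Delta(\gamma)\ge c\operatorname{dist}(\tfrac12\ell(\gamma),\mathcal V)^{2-\sigma}.$$

The constants do not depend on the combinatorics of $\gamma$.

*Proof.* **Step 1: pruning.** Regard $\gamma$ as a graph whose vertices include the pins. Repeat the following operations for as long as possible.

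* Suppress unpinned vertices of degree 2, keeping one vertex on each circle component.
* Delete unpinned vertices of degree at most 1, together with their edges.
* If a cycle has $q$ edges and length $a\le1/q$, delete its longest edge $e$.

The second operation needs no filling area. In the third, push $e$ onto the rest of the cycle across the cone over the cycle from one of its points. This cone has area at most $a^2/4\le a/(4q)\le\ell(e)/4$. So the final net $\gamma'$ satisfies
$$\Delta(\gamma)\ge\tfrac14(\ell(\gamma)-\ell(\gamma'))+\Delta(\gamma').\tag{3.1}$$

We claim that $\gamma'$ has boundedly many edges. First note that a graph with $v$ vertices and at least $6v/5$ edges has a cycle with at most $12(1+\log_2v)$ edges. Indeed, a minimal nonempty subgraph with at least this ratio has no vertex of degree at most 1 and no six consecutive vertices of degree 2. Hence at least $2^i$ non-backtracking walks of length $6i$ leave each of its vertices. Two of them have the same endpoint once $2^i>v$.

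Let $\gamma'$ have $m$ edges and $v$ vertices. Its unpinned circle components have length greater than 1, so $v\le\frac23m+\#\Pi+\Lambda$. At least $0.9m$ edges have length at most $10\Lambda/m$. For large $m$ these contain a cycle with $q\le C\log m$ edges and length at most $10\Lambda q/m\le1/q$. No such cycle remains, which proves the claim.

**Step 2: interpolation.** Let $g,h$ be maps of the same graph to the sphere, with $\ell(h)\le\ell(g)$. On an edge $e$ let $w_e=\sup_e|g-h|$, and let $\ell_e$ be the larger of the two lengths. Suppose that $w_e\le1$ and
$$\textstyle\sum_e\ell_ew_e^2\le\frac1{112}(\ell(g)-\ell(h)).\tag{3.2}$$

Let $g_s$ be the radial projection of $(1-s)g+sh$ to the sphere. We have $|(1-s)g+sh|^2=1-s(1-s)|g-h|^2$. So on $e$ the projection increases length by a factor at most $1+w_e^2$, and $|\partial_sg_s|\le2w_e$. The surface swept out by $\rho\,g_{2-2\rho}$, for $\frac12\le\rho\le1$, therefore has area at most $\frac38\ell(g)+7\sum\ell_ew_e^2$. Filling $h/2$ inside $\bar B_{1/2}$ gives
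$$\Delta(g)\ge\tfrac1{16}(\ell(g)-\ell(h))+\tfrac14\Delta(h).\tag{3.3}$$

**Step 3: straightening.** Subdivide $\gamma'$ into boundedly many edges of length at most $1/20$. Let $g$ parametrize each edge on $[0,1]$ with constant speed, and let $h$ parametrize the shortest geodesics with the same endpoints.

On one edge let the speeds be $a\ge a_0$, and put $w=g-h$. From $h''=-a_0^2h$ and $2h\cdot w=-|w|^2$ we get
$$a^2-a_0^2=\int|w'|^2-a_0^2\int|w|^2\ge3\sup|w|^2 .$$
Thus $w_e^2\le a(a-a_0)$, and (3.2) holds.

**Step 4: moving the vertices.** Let $\mathbf v$ be the list of vertex positions of $h$. For any list $\mathbf u$ with the same pins, let $\mathcal L(\mathbf u)$ be the sum of the geodesic distances along the edges. Choose $\mathbf u$ minimizing $\mathcal L(\mathbf u)+K|\mathbf u-\mathbf v|^2$. Then
$$K|\mathbf u-\mathbf v|^2\le\mathcal L(\mathbf v)-\mathcal L(\mathbf u).$$
For a large fixed $K$, all edges of $\mathbf u$ have length at most $1/2$. The two geodesic nets satisfy $w_e\le C|\mathbf u-\mathbf v|$, so (3.2) holds for them too. Combining (3.1) with two applications of (3.3),
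$$\Delta(\gamma)\ge\tfrac1{64}(\ell(\gamma)-\mathcal L(\mathbf u))\ge c|\mathbf u-\mathbf v|^2.\tag{3.4}$$

Contract the edges that have length zero at $\mathbf u$. On the configuration space of the contracted graph, $\mathcal L$ is smooth near $\mathbf u$, and minimality gives $|\nabla\mathcal L(\mathbf u)|\le C|\mathbf u-\mathbf v|$. Introduce variables $\omega_e\in S^{n-1}$ and the function
$$f(\mathbf u,\omega)=\textstyle\sum_e2\arcsin\big(\tfrac12\,\omega_e\cdot(u_{e^+}-u_{e^-})\big),$$
where $e^\pm$ are the endpoints of $e$. It is real analytic near the compact set where all edges have length at most $1/2$. When each $\omega_e$ is the direction of $u_{e^+}-u_{e^-}$, we have $f=\mathcal L$ and $|\nabla f|=|\nabla\mathcal L|$.

By Łojasiewicz's inequality [Ło], every point $z$ has a neighbourhood on which $|f-f(z)|^{2-\sigma}\le C|\nabla f|^2$ for some $\sigma\in(0,1]$. Finitely many such neighbourhoods cover the compact set, and only finitely many graphs occur. Let $\mathcal V$ consist of the corresponding numbers $f(z)/2$, and take the least $\sigma$. Then
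$$\operatorname{dist}(\tfrac12\mathcal L(\mathbf u),\mathcal V)^{2-\sigma}\le C|\mathbf u-\mathbf v|^2 .$$
With (3.4), this proves the proposition. ∎

## 4. Monotonicity and the proof of Theorem B

Let $E$ be almost minimal relative to $\Gamma$. We consider centres in a fixed compact subset of $U$ and take $r_0$ small. Constants do not depend on the centre or the radius. Put
$$\Theta_p(r)=r^{-2}|E\cap B_r(p)|,\qquad\lambda_p(r)=r^{-1}\mathcal H^1(E\cap\partial B_r(p)),\qquad\mu_{p,r}=\mathcal H^2\llcorner E_{p,r}.$$

**Lemma 4.1.** *For almost every $r<R_p$ there is a net $\gamma$ with pins $\Pi_p$ such that*
$$\ell(\gamma)\le(1+Cr^\alpha)\lambda_p(r)+r^\alpha,\qquad\Theta_p(r)\le(1+Cr^\alpha)\operatorname{Fill}(\gamma)+Cr^\alpha .$$

*Proof.* Pull back by $\Psi_p$ and rescale $r$ to 1. This accounts for the factors $1+Cr^\alpha$. Call the resulting set $\tilde E$, and put $\Sigma=(\tilde E\cap S^{n-1})\cup\Pi_p$.

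For almost every $r$, the set $\Sigma$ has finite length, and the sphere avoids the T-points and is transverse to the Y-curves. By the coarea formula, the P-points where $\tilde E$ is tangent to the sphere form a set of zero length. So outside a compact set $Q\supset\Pi_p$ of zero length, $\Sigma$ is locally a $C^1$ arc or tripod.

A cap of radius $\eta$ can be collapsed radially to its centre by a $(1+C\eta/d)$-Lipschitz map that is supported in the concentric cap of radius $d\gg\eta$ and is a diffeomorphism outside the small cap. Collapse tiny caps centred at the pins. The rest of $Q$ is then at distance at least $2d>0$ from the pins. Cover it by finitely many caps whose radii have sum $\ll d$, and collapse caps containing their images one after another. Choose each radius generically, so that the boundary of the cap avoids the vertices and the current image of $Q$, and is transverse to the arcs.

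The composite map $\kappa$ fixes the pins, and $\gamma=\kappa(\Sigma)$ is a net. Its Lipschitz constant is as close to 1, and its displacement as small, as we wish. Extend $\kappa$ to $\mathbb R^n$, preserving $|x|$, by interpolating with the identity in a shell whose thickness is this displacement. The extension fixes $L_p$ and has bounded Lipschitz constant, so it adds arbitrarily little area.

Let $Z$ be the image of a Lipschitz null-homotopy of $\hat\gamma$. The abstract cone over $\hat\gamma$ is a compact contractible polyhedron, hence an absolute Lipschitz retract. So there is a Lipschitz map $f:\bar B_1\to Z$ that fixes $\hat\gamma$. Put
$$f_\eta=\mathrm{id}+\chi(\operatorname{dist}(\cdot,\gamma)/\eta)(f-\mathrm{id}),$$
where $\chi$ increases from 0 on $[0,1]$ to 1 on $[2,\infty)$. These maps are uniformly Lipschitz, so they send $\kappa(\tilde E)\cap\bar B_1$ to sets of area at most $|Z|+o(1)$ as $\eta\to0$.

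Each $f_\eta$ is the identity near $\gamma$. Its restriction to $(\kappa(\tilde E)\cup L_p)\cap\bar B_1$ therefore extends to a Lipschitz map of $\mathbb R^n$ that preserves $\bar B_1$ and fixes its exterior. Apply almost minimality to the composition of this map with $\kappa$. ∎

Fix $p$, take it as the origin, and drop it from the notation. Let $\varrho$ be the image under $x\mapsto|x|$ of the measure $(1-|\nabla^E|x||)\,\mathcal H^2\llcorner E$. Note that $1-|\nabla^E|x||\ge|x^\perp|^2/(2|x|^2)$, where $\perp$ denotes the component normal to $E$. The coarea formula gives
$$d\Theta=r^{-2}d\varrho+(\lambda-2\Theta)\,dr/r .$$

By Lemma 4.1 and $\operatorname{Fill}\le\ell/2$, the function $e^{Cr^\alpha}(1+\Theta)$ is nondecreasing. Applying this at corners, then on $\Gamma$, then off $\Gamma$, we obtain
$$|E\cap B_r(p)|\le Cr^2\qquad(r\le r_0).\tag{4.1}$$
In particular, rescalings of $E$ cannot concentrate area on points or segments.

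**Proposition 4.2.** *There are a finite set $\mathcal V$ and constants $c,C_1,\sigma>0$, independent of $p$, such that $W_p=\Theta_p+C_1r^\alpha$ satisfies*
$$dW_p\ge r^{-2}d\varrho+\big(r^\alpha+c\operatorname{dist}(W_p,\mathcal V)^{2-\sigma}\big)\,dr/r\quad\text{on }(0,R_p).\tag{4.2}$$
*Moreover, let $f$ be smooth and supported in $\{1/K<|x|<K\}$. Suppose that $2Kr_2<R_p$ and that $\operatorname{spt}f$ misses $\Gamma_{p,r}$ for all $r\in[r_1,r_2]$. Then*
$$|\mu_{p,r_2}(f)-\mu_{p,r_1}(f)|\le C(K,\|f\|_{C^1})\,\big(W_p(2Kr_2)-W_p(r_1/2K)\big)^{\sigma/2}.\tag{4.3}$$

*Proof.* For (4.2) it suffices to show that
$$\lambda-2\Theta\ge c\operatorname{dist}(\Theta,\mathcal V)^{2-\sigma}-Cr^\alpha\quad\text{for almost every }r.$$
By (4.1) this is clear if $\lambda$ exceeds a large constant. Otherwise Proposition 3.1 applies to the net of Lemma 4.1, and gives
$$u:=\tfrac12\ell(\gamma)-\Theta+Cr^\alpha\ge c\operatorname{dist}(\tfrac12\ell(\gamma),\mathcal V)^{2-\sigma}.$$
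The triangle inequality then yields $\operatorname{dist}(\Theta,\mathcal V)^{2-\sigma}\le C(u+r^\alpha)\le C(\lambda-2\Theta+Cr^\alpha)$.

For (4.3), differentiate:
$$r\frac d{dr}\mu_{p,r}(f)=-\int\big(\operatorname{div}^E(fx)+\nabla f\cdot x^\perp\big)\,d\mu_{p,r}.$$
Almost minimality, applied to $x\pm c\,r^{\alpha/2}f(x)x$, bounds the integral of the first term by $Cr^{\alpha/2}$. By Cauchy–Schwarz and (4.2), the whole expression is bounded by $C(W(Kr)-W(r/K))^{1/2}$.

Let $a_i$ be the length of the interval $J_i=[W(2^{i}),W(2^{i+1})]$. By (4.2), $a_i\ge c\inf_{J_i}\operatorname{dist}(\cdot,\mathcal V)^{2-\sigma}$. Hence $\sup_{J_i}\operatorname{dist}(\cdot,\mathcal V)\le Ca_i^{1/(2-\sigma)}$, and
$$\sqrt{a_i}\le C\int_{J_i}\operatorname{dist}(w,\mathcal V)^{-1+\sigma/2}\,dw .$$
Since $\mathcal V$ is finite, sums over consecutive indices satisfy $\sum\sqrt{a_i}\le C(\sum a_i)^{\sigma/2}$. Integrating the bound on the derivative gives (4.3). ∎

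*Proof of Theorem B.* The monotone function $W_p$ has a limit at 0. By (4.3), $\mu_{p,r}(f)$ converges whenever $\operatorname{spt}f$ misses $L_p\cup\{0\}$. By (4.1) it converges for every test function. The limit measure is invariant under rescaling, and (F1) gives the remaining assertions. ∎

## 5. Reifenberg minimizers and their limits

Fix $\Gamma$ and $\beta\ne0$ as in Theorem A. A compact set $X\supset\Gamma$ *spans* if $\beta$ vanishes in the Čech group $\check H_1(X;\mathbb Z)$. Equivalently, $\beta$ bounds an integral current in every open neighbourhood of $X$. Fang's theorem [Fa] states that there is a spanning set $X$ of least area. Let $E=\operatorname{spt}(\mathcal H^2\llcorner X)$.

We may assume that $X=E\cup\Gamma$. Indeed, let $K$ be the union of the cubes of a fine grid that meet $E\cup\Gamma$. The set $X$ has zero area in every other cube. Federer–Fleming projections in the cells not contained in $K$ therefore map $X$ into the union of $K$ and the 1-skeleton, fixing $\Gamma$. So $\beta$ bounds in $K$. Since the grid is arbitrarily fine, $E\cup\Gamma$ spans.

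By functoriality of Čech homology,
$$|X|\le|\phi(X)|\quad\text{if $\phi:X\to\mathbb R^n$ is continuous and $\phi|_\Gamma$ is homotopic to the identity within $\Gamma$.}\tag{5.1}$$
In particular $E$ is minimal relative to $\Gamma$, and Section 4 applies.

The next lemma is known [DH, FFL]. We include its short proof.

**Lemma 5.1.** *If $T'$ is an integral current with $\partial T'=\beta$, then $|X|\le\operatorname{Size}(T')$.*

*Proof.* Size is lower semicontinuous along sequences of integral currents with bounded mass and fixed boundary [Mo, DH]. Projection onto a ball containing $\Gamma$ increases neither size nor mass. So $\operatorname{Size}+\varepsilon\mathbf M$ has a compactly supported minimizer $T_\varepsilon$ with boundary $\beta$.

Its varifold with weight $1+\varepsilon|\theta|\ge1$ is stationary off $\Gamma$. The monotonicity formula gives $|\operatorname{spt}T_\varepsilon|=\operatorname{Size}(T_\varepsilon)$. Since $\Gamma\cup\operatorname{spt}T_\varepsilon$ spans, $|X|\le\operatorname{Size}(T')+\varepsilon\mathbf M(T')$. Let $\varepsilon\to0$. ∎

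### States and limits

The *state* at $(z,r)$ is the pair $\mathfrak s(z,r)=(\mu_{z,r},\mathcal H^1\llcorner\Gamma_{z,r})$. By (4.1), all states lie in a set that is compact for weak convergence. Fix a metric on this set.

If $r_j\to0$, a subsequence of $\mathfrak s(z_j,r_j)$ converges to a pair $(\mathcal H^2\llcorner F,\mathcal H^1\llcorner L)$, where $F$ and $L$ are the supports. We call $(F,L)$ a *limit* and write $E_{z_j,r_j}\to F$. The set $L$ is empty, a line, or a finite union of rays from a point. The set $F$ is minimal off $L$, and $X_{z_j,r_j}\to F\cup L$ locally in Hausdorff distance. By a diagonal argument, limits of rescalings of limits are again limits.

Estimates (4.1) and (4.3) give the following.

**(SL)** *Suppose that $s_j\le r_j$, $r_j/R_{p_j}\to0$, and $W_{p_j}(Kr_j)-W_{p_j}(s_j/K)\to0$ for every $K$. Then the distance between $\mathfrak s(p_j,r_j)$ and $\mathfrak s(p_j,s_j)$ tends to 0.*

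**Lemma 5.2.** *For every $\varepsilon>0$ there is $N$ such that, for each $z\in E$, the interval $(0,r_0)$ can be partitioned into at most $N$ intervals on each of which $\mathfrak s(z,\cdot)$ oscillates by at most $\varepsilon$.*

*Proof.* States depend uniformly continuously on $\log r$. So intervals of bounded logarithmic length need only boundedly many pieces.

First consider $\mathfrak s(p,\cdot)$ on $(0,R_p)$. Divide this range into boundedly many intervals on which $W_p$ increases by at most $\eta$. Remove from each its end pieces of logarithmic length $\log K$. By (SL), the oscillation on what remains is small if $\eta$ is small and $K$ is large.

Now let $x$ be a nearest point of $\Gamma$ to $z$, and let $v$ be a nearest corner to $x$. Apply the first case to $z$ for $r<R_z$, to $x$ for $K|z-x|\le r<R_x$, and to $v$ for $K|z-v|\le r<r_0$. In the last two ranges, the change of centre translates the state by at most $1/K$. The remaining radii form boundedly many intervals of bounded logarithmic length. ∎

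### Books

When $L=\mathbb Re$ is a line, with $|e|=1$, we write points as $te+y$ with $y\perp e$. A *book* with $k\ge0$ *pages* is a set $\mathbf C=H_1\cup\dots\cup H_k$, where $H_i=L+\mathbb R_+\nu_i$ for distinct unit vectors $\nu_i\perp e$. For $I\subset\{1,\dots,k\}$ put
$$\nu_I=\textstyle\sum_{i\in I}\nu_i,\qquad \mathbf C_I=L\cup\bigcup_{i\in I}H_i .$$

**Lemma 5.3.** *Let $(F,L)$ be a limit, and let $x\in L$ not be a limit of corners. There are $x_i\in L$ with $x_i\to x$, and $s_i\to0$, such that $F_{x_i,s_i}$ converges to a book.*

*Proof.* By (4.2), the area ratios of $F$ at $x$ are monotone for small radii. So a blow-up $F'$ of $F$ at $x$ has constant area ratios, and it is a cone by (SL). For the same reason, a blow-up of $F'$ at a nonzero point of its axis is a cone. This second cone is invariant under translation along the axis and has locally finite area, so it is a book. Take a diagonal sequence. ∎

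A *book sequence* is a sequence $E_j=E_{p_j,r_j}$ converging to a book, where $p_j\in\Gamma$ is not a corner and $r_j/R_{p_j}\to0$. We write $\Gamma_j$ and $X_j$ for the corresponding rescalings.

**Lemma 5.4.** *Let $E_j\to\mathbf C$ be a book sequence, and let $I\subset\{1,\dots,k\}$.*

*(a) We have $|\nu_I|\le1$. Consequently $k\le3$.*

*(b) Suppose that for some $\kappa_j>0$ the set $X_j\cap\{|t|<\kappa_j,\ |y|<2\}$ has a relatively open and closed subset $A_j$ disjoint from $\Gamma_j$. Suppose that the sets $A_j$ accumulate only on $\mathbf C_I$, and their relative complements only on $\mathbf C_{I^c}$. Then $\nu_I=0$.*

*Proof.* Straighten $\Gamma_j$ to $L$ by a shear that preserves $t$. This changes areas by factors $1+o(1)$.

We first squash $X_j$ onto the book. Put
$$\pi_j(y)=\textstyle\sum_i\big(y\cdot\nu_i-M|y-(y\cdot\nu_i)\nu_i|-\varepsilon_j\big)_+\nu_i ,$$
where $M$ is so large that the terms have disjoint supports, and $\varepsilon_j\to0$ slowly. Let $\chi\in C_c^\infty(B_1)$ be a cutoff equal to 1 on $B_{1-\eta}$, and set $\phi_j=\mathrm{id}+\chi\,(\pi_j(y)-y)$.

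The map $\phi_j$ preserves $t$, fixes $L$, and sends $B_{1-\eta}$ into $(\mathbf C\cup L)\cap B_1$. On $X_j\cap B_1$ we have $\pi_j(y)-y\to0$ uniformly, so $|D\phi_j|\le C$ there for large $j$, with $C$ independent of $\eta$. The image of $X_j\cap B_1\setminus B_{1-\eta}$ therefore has area at most $C\eta$, and it misses $B_{1/2}$. Since $|X_j\cap B_1|\to|\mathbf C\cap B_1|$ and $\eta$ is arbitrary, (5.1) forbids any fixed saving of area inside $B_{1/2}$.

Suppose that $\nu_I\ne0$. Take $0\le\zeta\in C_c^\infty(B_{1/4})$ with $\int_L\zeta=1$, and put $\Phi=\mathrm{id}+a\zeta\nu_I/|\nu_I|$ for small $a>0$. This decreases the area of $\mathbf C_I$ by $a|\nu_I|+O(a^2)$. The strip between $L$ and $\Phi(L)$ has area $a$.

(a) For $i\in I$, map $H_i$ continuously to the union of $\Phi(H_i)$ and the strip, fixing $L$ and all points outside $B_{1/2}$. Leave the other pages fixed. This saves $a(|\nu_I|-1)+O(a^2)$, so $|\nu_I|\le1$. In particular $\nu_i\cdot\nu_l\le-1/2$ for $i\ne l$, which forces $k\le3$.

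(b) We may assume $\kappa_j<1/4$. Let $\Sigma_j$ be a radial homeomorphism, supported in $B_{1/2}$, that maps $B_{\kappa_j/2}$ onto $B_{1/4}$. Use the map $\Phi\circ\Sigma_j\circ\phi_j$ on $A_j$, and $\Sigma_j\circ\phi_j$ on the rest of $X_j$.

The two formulas agree outside $B_1\cap\{|t|\le\kappa_j/2\}$, so the resulting map is continuous. Its restriction to the wire is homotopic to the identity. If $\varepsilon_j\to0$ slowly enough, then inside $B_{1-\eta}$ the map $\phi_j$ sends $A_j$ into $\mathbf C_I$ and its relative complement into $\mathbf C_{I^c}$. So $X_j\cap B_{1-\eta}$ is finally mapped into $\Phi(\mathbf C_I)\cup\mathbf C_{I^c}$. This saves $a|\nu_I|+O(a^2)$, a contradiction. ∎

## 6. A Liouville theorem

The next result excludes chains of small handles along the wire, such as those of Scherk's singly periodic surface. The vector field in Step 3 is a variant of one used by Simon [S2].

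**Proposition 6.1.** *Let $(F,L)$ be a limit of rescalings centred on $\Gamma$ away from the corners, with $r_j/R_{p_j}\to0$. Let $\mathbf C$ be a book with $k\ge1$ pages. Suppose that $F_{x_i,R_i}\to\mathbf C$ whenever $x_i\in L$ and $R_i\to\infty$. Then $F\cup L=L\times\mathcal N$, where $\mathcal N\subset e^\perp$ is a finite forest with straight edges, exactly $k$ of which are infinite rays. Every vertex other than 0 is a triple junction.*

*Proof.* By (F3) there is $R_0$ such that $F=F_0\cup F_1\cup\dots\cup F_k$. Here $F_0\subset\{|y|\le2R_0\}$ is closed, and the other $F_i$ are disjoint graphs
$$y=s\nu_i+u_i(t,s),\qquad s\ge R_0,\qquad u_i\perp e,\nu_i,$$
which meet $F_0$ exactly along their boundaries. The quantity $|u_i|/s+|\nabla u_i|+s|\nabla^2u_i|$ is small, and it tends to 0 as $s\to\infty$, uniformly in $t$.

**Step 1: the graphs are bounded.** Let $\omega\perp e,\nu_i$ be a unit vector. The function $y\cdot\omega-\varepsilon s$ is harmonic on $F_i$. It is at most $R_0$ on $\{s=R_0\}$, and also on $\{s=S\}$ for large $S$. The function $t^2+2S^2-2s^2$ is superharmonic and nonnegative on the strip between these curves, and tends to infinity with $|t|$.

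Subtract a small multiple of the second function from the first and apply the maximum principle. This gives $y\cdot\omega\le R_0+\varepsilon s$ for every $\varepsilon>0$. Hence $|u_i|\le R_0$, and interior estimates give $|\nabla u_i|\le C/s$. It follows that $|y^\perp|\le C$ almost everywhere on $F$.

**Step 2: a lower bound for slices.** Let $N_t=\{y:te+y\in F_0\}\cup\{0\}$. We claim that
$$g(t):=\mathcal H^1(N_t)-kR_0\ge0 .$$
We may assume that the length is finite. The compact set $N_t$ contains the *terminals* $y_i=R_0\nu_i+u_i(t,R_0)$.

Consider a component of $N_t$, with terminals indexed by $I$. Suppose that it does not contain 0. Then it lies in an open and closed subset of $N_t$ that contains neither 0 nor any other terminal. Adding the slices of the graphs splits the whole slice of $F\cup L$ into two disjoint closed sets. On any bounded region, this splitting persists in a thin slab for the sets converging to $F\cup L$. Rescale about $te$ by larger and larger factors and take a diagonal sequence. Lemma 5.4(b) applies to this sequence and gives $\nu_I=0$.

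A continuum of finite length is arcwise connected. So each component contains a finite tree joining its terminals, and joining them to 0 if it contains 0. Root the tree at $o=0$ in that case, and at any vertex $o$ otherwise. In both cases $o\cdot\nu_I=0$.

Orient the edges away from the root. For an edge from $q$ to $q'$, let $J$ index the terminals beyond it. By Lemma 5.4(a), its length is at least $(q'-q)\cdot\nu_J$. Summing over the edges, the tree has length at least
$$\textstyle\sum_{i\in I}(y_i-o)\cdot\nu_i=R_0\,\#I .$$
This proves the claim. If $g(t)=0$, then up to a set of zero length $N_t$ is the union of these trees, and their edges are straight.

**Step 3: the excess vanishes.** Put $\tau=|e^\perp|$. Let $|\nabla u|$ mean $|\nabla u_i|$ on $F_i$ and 0 on $F_0$. For large $R$, let $Q_R$ be the part of $F\cap\{|t|\le R\}$ that lies in $F_0$ or in some $F_i\cap\{s\le R\}$. Define
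$$\mathcal E(R)=\int_{-R}^Rg\,dt+\int_{Q_R}(\tau^2+|\nabla u|^2)\,d\mathcal H^2 .$$
By (4.1), $\mathcal E(R)\le CR^2$.

Let $\chi_0$ be a cutoff equal to 1 on $[-1,1]$ and supported in $(-2,2)$. Put $\chi=\chi_0(t/R)$. Put $\psi=\chi_0(s/R)$ on $F_i$ and $\psi=1$ on $F_0$. The field $\chi\psi y$ vanishes on $L$, so a cutoff near $L$ shows that $F$ is stationary for it. Step 1 gives
$$\operatorname{div}^Fy=1+\tau^2,\qquad e^\top\!\cdot y=-e^\perp\!\cdot y^\perp=O(\tau),\qquad\nu_i^\top\!\cdot y=s+O(|\nabla u|)\ \text{ on }F_i .$$
With $w=(s\psi)'$ on $F_i$ and $w=1$ on $F_0$, stationarity therefore yields
$$\int_F\chi w+\int_F\chi\psi\tau^2\le\frac CR\int_{Q_{2R}\setminus Q_R}(\tau+|\nabla u|).\tag{6.1}$$

Let $J_i$ be the area element of $F_i$, so that $J_i-1$ is comparable to $|\nabla u_i|^2$. Since $\int_{R_0}^\infty w\,ds=-R_0$, the coarea inequality on $F_0$ gives
$$\int_F\chi w\ge\int\chi g\,dt+\sum_i\iint\chi w\,(J_i-1)\,ds\,dt .$$
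We have $w=1$ for $s\le R$, while $|w|\le C$ and $|\nabla u|^2\le C|\nabla u|/R$ for $s\ge R$. So (6.1) and Cauchy–Schwarz give
$$\mathcal E(R)\le\frac CR\int_{Q_{2R}\setminus Q_R}(\tau+|\nabla u|)\le C\big(\mathcal E(2R)-\mathcal E(R)\big)^{1/2}.$$
If $\mathcal E\not\equiv0$, this forces $\mathcal E\to\infty$, and then $\mathcal E(2R)\ge8\mathcal E(R)$ for all large $R$. That contradicts $\mathcal E\le CR^2$. Hence $\mathcal E\equiv0$.

Since $\tau=0$, stationarity gives $\int_F\partial_tf=\int_F\operatorname{div}^F(fe)=0$ for all test functions $f$ supported off $L$. So $F$ is invariant along $L$. Since $\nabla u=0$ and $g=0$, and $F$ is the support of its area measure, Step 2 shows that the cross-section is a forest as stated. Its vertices other than 0 are triple junctions by (F2). ∎

## 7. Cutting across the wire

A *face* of $E$ is a connected component of the set of P-points of $E\setminus\Gamma$. Let $G$ be an abelian group. A *multiplicity* $\theta$ assigns an element of $G$ to each P-point with a chosen orientation of its tangent plane. It is locally constant, and it changes sign with the orientation. Thus each face has a pair of *values* $\pm\theta$.

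We call $\theta$ *balanced* if at each Y-point the values on the three sheets sum to zero, when the sheets are oriented to induce the same orientation on the Y-curve. Fix a balanced $\theta$ throughout Sections 7 and 8.

For a book sequence $E_j\to\mathbf C$, the *main faces* of $E_j$ are those containing the smooth discs that converge to $\mathbf C\cap B_{1/4}(\nu_i)$.

**Proposition 7.1.** *Let $E_j\to\mathbf C$ be a book sequence, where $\mathbf C$ has $k$ pages. Along a subsequence there are $t_j\to0$ such that the discs $D_j=\{t=t_j,\ |y|\le1\}$ have the following property. If the closure of a face meets $D_j\setminus\Gamma_j$, then each of its values is a sum of at most $k!$ values of main faces.*

*Proof.* We will use the following consequence of (F3) and of continuity in $s$.

**(†)** Suppose that the state of $E_j$ at $(x,s)$ is close enough to a given book for all $s\in[s_1,s_2]$. Then, in coordinates centred at $x$, the set $E_j\cap\{s_1/2\le|y|\le2s_2,\ |t|\le|y|\}$ lies in connected smooth sheets, one for each page.

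We argue by induction on $k$, measuring all radii in the rescaled picture.

Suppose that $k=0$. Let $z\in E_j\cap B_2$ have distance $d>0$ from $\Gamma_j$, with nearest point $x$. Interior monotonicity gives $|E_j\cap B_d(z)|\ge\pi d^2$. Hence $W_x(4)\ge W_x(2d)\ge\pi/4$, which is impossible for large $j$. So no face meets $B_2$, and we take $t_j=0$.

Now let $k\ge1$ and put $\vartheta=k\pi/2$. Choose $0<\eta<\pi/2$ such that $[\vartheta-\eta,\vartheta)$ misses $\mathcal V$. For $|t|\le1$ let $x_j(t)$ be the point of $\Gamma_j$ at height $t$, and set
$$b_j(t)=\inf\{s>0:W_{x_j(t)}(s)\ge\vartheta-\eta\}.$$
For fixed $s$ we have $W_{x_j(t)}(s)\to\vartheta$ uniformly in $t$. Thus $m_j:=\sup b_j\to0$.

By (4.2), $W$ crosses any interval $[\vartheta-\eta,\vartheta-\varepsilon]$ within a range of radii of bounded logarithmic length. So (SL) gives:

**(∗)** If $|h_j|\le1$, $0<s_j\le1$ and $b_j(h_j)/s_j\to0$, then $(E_j-x_j(h_j))/s_j\to\mathbf C$.

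If $b_j(0)=0$ along a subsequence, take $t_j=0$. By (∗) and (†), all of $E_j\cap D_j\setminus\Gamma_j$ lies in the main faces, and we are done.

Otherwise put $K_j=m_j^{-1/2}$ and start at $h=0$. Whenever some $h'$ with $|h'-h|\le K_jb_j(h)$ has $b_j(h')>2b_j(h)$, move to $h'$. This process stops after a total displacement of at most $2K_jm_j\to0$. It produces $h_j\to0$ and $\bar b_j=b_j(h_j)>0$ such that
$$b_j(t)\le2\bar b_j\quad\text{for }|t-h_j|\le K_j\bar b_j .$$

Take $x_j(h_j)$ as the origin, and let $F$ be a subsequential limit of $E_j/\bar b_j$. By the last inequality, (∗) and a diagonal argument, $F$ satisfies the hypothesis of Proposition 6.1. So $F\cup L=L\times\mathcal N$.

Near 0, the set $F$ is a book $\mathbf C'$ with $k'$ pages. Monotonicity and the definition of $\bar b_j$ give $k'\pi/2\le\vartheta-\eta$. Hence $k'<k$.

Choose $\kappa_j\to0$ so slowly that $E_j/(s_j\bar b_j)\to\mathbf C'$ whenever $\kappa_j\le s_j\to0$. Apply the induction hypothesis to $E_j/(\kappa_j\bar b_j)$. It gives a disc of radius $\kappa_j\bar b_j$ at height $o(\kappa_j\bar b_j)$. Let $D_j$ lie at this height.

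Fix $K$ large and $\kappa$ small. We follow $D_j$ from the outside in.

1. Where $|y|\ge K\bar b_j$, it meets only main faces, by (∗) and (†).
2. Where $\kappa\bar b_j\le|y|\le K\bar b_j$, (F3) shows that the sheets and junctions of $E_j$ follow the edges and vertices of $\mathcal N$. Cutting an edge of $\mathcal N$ leaves a side that does not contain 0. Adding the balance equations on that side expresses the value on the edge as a sum of at most $k$ values on infinite rays. These are values of main faces.
3. Where $\kappa_j\bar b_j\le|y|\le\kappa\bar b_j$, by (†) it meets only the sheets that continue the $k'$ edges of $\mathcal N$ at 0. These belong to the main faces of $E_j/(\kappa_j\bar b_j)$.
4. Where $|y|\le\kappa_j\bar b_j$, each value is by induction a sum of at most $k'!$ values of these last faces.

Since $k'!\,k\le k!$, the proof is complete. ∎

## 8. Reduction to finitely many values

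Call $x\in E$ *$s$-thick* if $B_s(x)$ misses $\Gamma$ and $E\cap B_s(x)$ is a connected smooth surface whose second fundamental form has norm at most $1/(100s)$. This surface is a nearly flat disc, and $x$ is also $s'$-thick for $s'<s$.

Two $s$-thick points at distance less than $s$ lie in the same face. So for $s\le r$, at most $C(r/s)^n$ faces have an $s$-thick point in a given ball of radius $r$.

Below, every set $A\subset G$ is symmetric and contains 0.

**Lemma 8.1.** *There is $\delta>0$ with the following property. Let $z\in E$ and $r\le\delta$. Suppose that $A$ contains all sums of at most six values of $\theta$ at $\delta r$-thick points of $B_{2r}(z)$. Then there is no connected set $Z\subset E\setminus\Gamma$ of diameter $r$, containing $z$, each point of which lies in the closure of a face with values outside $A$.*

*Proof.* Suppose there are counterexamples with $\delta_j\to0$. Rescale them by $(z_j,r_j)$ and pass to a limit $(F,L)$. The closures of the rescaled sets $Z_j$ converge to a continuum $Z_\infty\subset(F\cup L)\cap\bar B_1$ of diameter 1.

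Consider a P-point or Y-point of $F\setminus L$ in $\bar B_1$. By (F3), every nearby face of $E_j$ has a point in $B_2$ that is thick at a scale independent of $j$. So $Z_\infty$ contains no such point. Since T-points are isolated, $Z_\infty\subset L$. Hence $Z_\infty$ contains a segment.

Apply Lemma 5.3 at an interior point of this segment that is not a limit of corners. A diagonal argument gives a book sequence, with centres converging to this point and with radii $s_j\to0$ as slowly as we wish. We may therefore assume that its main faces contain $\delta_j$-thick points of $B_2$, and that $Z_j$ lies within $o(s_j)$ of $\Gamma_j$.

Since $k!\le6$, Proposition 7.1 gives a disc of radius $s_j$ across $\Gamma_j$ that $Z_j$ does not meet. In a fixed large ball $\Gamma_j$ is a tree, so this disc separates its $s_j/2$-neighbourhood. The set $Z_j$ has points on both sides, which contradicts its connectedness. ∎

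Fix this $\delta$.

**Lemma 8.2.** *There is $0<\varepsilon<\min(\delta,r_0)$ with the following property. Suppose that $r\le r'\le\varepsilon$ and that $\mathfrak s(z,\cdot)$ oscillates by at most $\varepsilon$ on $[r,r']$. Then every face with a $\delta r$-thick point in $B_{2r}(z)$ has a $\delta r'/2$-thick point in $B_{3r'}(z)$.*

*Proof.* Take counterexamples with $\varepsilon_j\to0$. Along a subsequence, the states $\mathfrak s(z_j,s)$ converge to one limit $(F,L)$, uniformly for $s\in[r_j,r_j']$. The rescaled thick points converge to a $\delta$-thick point $x$ of $F$.

By (F3), for large $j$ and every $s\in[r_j,r'_j]$, the set $E_{z_j,s}\cap B_{3\delta/4}(x)$ is a single smooth disc, and it has a $\delta/2$-thick point near $x$. The corresponding discs in $E$ overlap for nearby values of $s$. So they all lie in one face, a contradiction. ∎

**Theorem 8.3.** *Let finitely many faces be given. There is a balanced multiplicity that takes only finitely many values and agrees with $\theta$ on these faces.*

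*Proof.* Call two faces adjacent if their closures share a Y-point. An *$A$-cluster* is a connected component of the adjacency graph on the faces with values outside $A$. We identify it with the union of its faces and the Y-points in their closures. This is a path-connected subset of $E\setminus\Gamma$.

**Step 1: a tree of clusters.** Let $A_0$ be a finite set that contains the values on the given faces, and all sums of at most six values at $\delta\varepsilon$-thick points of $E$. By Lemma 8.1, no $A_0$-cluster contains a path of diameter $\varepsilon$. So every $A_0$-cluster has diameter at most $\varepsilon$.

Build a tree as follows. Its root is the family of all faces, with $A(\text{root})=A_0$. The children of a node $Z$ are the $A(Z)$-clusters contained in $Z$. There may be infinitely many.

For a child $Z'$ of diameter $\rho$, pick $z'\in Z'$. Obtain $A(Z')$ from $A(Z)$ by adding all sums of at most six values at $\delta\rho/2$-thick points of $B_{5\rho}(z')$. The number of elements added is uniformly bounded.

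**Step 2: the depth is bounded.** Let $Z_1\supset\dots\supset Z_d$ be successive descendants of the root, with diameters $\rho_1\ge\dots\ge\rho_d$. Pick $z\in Z_d$, and take the partition of Lemma 5.2 for $z$ and $\varepsilon$.

Suppose that $\rho_i$ and $\rho_{i+1}$ lie in the same interval of the partition. By Lemma 8.2, $A(Z_i)$ contains all sums of at most six values at $\delta\rho_{i+1}$-thick points of $B_{2\rho_{i+1}}(z)$. Then $Z_{i+1}$ contradicts Lemma 8.1.

Hence $d\le N$. It also follows that the sets $A(Z)$ have uniformly bounded cardinality.

**Step 3: reassigning values.** We prove the following claim by induction on $h$.

*If a node $Z$ has at most $h$ generations below it, then $\theta$ can be changed on its children alone so that it remains balanced and takes at most $M_h$ values on $Z$. Here $M_h$ does not depend on $Z$.*

For $h=0$, all values on $Z$ already lie in $A(Z)$.

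For the inductive step, let $Z'$ be a child of $Z$. Change $\theta$ within $Z'$ so that it takes values $g_1,\dots,g_m$ there, with $m\le M_{h-1}$. Every face adjacent to $Z'$ but outside it has values in $A(Z)$.

List all true equations $u+v+w=0$ in which each term is either one of the $g_i$ or an element of $A(Z)$. They include every balance equation involving $Z'$, and the equations $u+v+0=0$ for reversal of orientation. Now regard the $g_i$ as unknowns. We obtain a solvable linear system, and substituting any solution for the $g_i$ on $Z'$ keeps the multiplicity balanced.

As $Z'$ ranges over all children of $Z$, only a bounded number of different systems occurs, because the number of unknowns and the cardinality of $A(Z)$ are bounded. Choose one solution of each system, and use it on every child that has this system.

No Y-point involves two different children, so all these changes can be made at once. The result is balanced, and it takes boundedly many values on $Z$. This proves the claim.

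Apply the claim to the root. The given faces have values in $A_0$, so they are unchanged. ∎

## 9. Proof of Theorem A

Since $X$ spans, there are integral currents $T_i$ with $\partial T_i=\beta$, supported within distance $1/i$ of $X$. Let $G$ be the group of integer sequences modulo those that are eventually zero.

**Step 1: a balanced multiplicity with values in $G$.** By (F2), near a P-point or Y-point there is a local Lipschitz retraction $\pi$ onto $E$. For large $i$, the local push-forward $\pi_\#T_i$ has no boundary in a smaller neighbourhood. By the constancy theorem it has a constant integer multiplicity on each sheet. At a Y-point these multiplicities balance, by Stokes' theorem.

Two such retractions are homotopic within $E$ on a smaller neighbourhood. By the homotopy formula they give the same multiplicities for large $i$, since $E$ supports no nonzero rectifiable 3-current. So the sequences of multiplicities define a balanced $G$-valued multiplicity $\theta$.

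**Step 2: forms that detect the boundary.** Around an interior point of each arc $a$ of $\Gamma$, choose a small cylinder $\{|t|<\rho,\ |y|<\rho\}$ in which $\Gamma$ is a graph with $|y|<\rho/4$. The map $(t,|y|)$ sends the Y-points and T-points to a null set of the plane. So some sphere $\{t=t_0,\ |y|=s_0\}$ in the cylinder, with $s_0>\rho/2$, meets $X$ only in P-points.

Put $\omega_a=\chi(t)\psi(|y|)\,dt$. Here $\chi$ has integral 1 and is supported near $t_0$, and $\psi$ drops from 1 to 0 near $s_0$. We can arrange that $X\cap\operatorname{spt}d\omega_a$ is a compact set of P-points, so that it meets finitely many faces. Let $\pi$ be the nearest-point projection onto $E$ near this set. Since $d\omega_a$ is closed, the homotopy formula gives, for large $i$,
$$\beta(\omega_a)=T_i(d\omega_a)=(\pi_\#T_i)(d\omega_a).\tag{9.1}$$

**Step 3: integer multiplicities.** Theorem 8.3 gives a balanced $\theta'$ with finitely many values in $G$, equal to $\theta$ on all faces that meet the sets $\operatorname{spt}d\omega_a$. Choose an integer sequence representing each value.

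Only finitely many relations $u+v=0$ and $u+v+w=0$ hold among these values. So all of them hold for the $i$-th entries when $i$ is large. Fix such an $i$, so large that (9.1) also holds and that the $i$-th entries of $\theta'$ are the multiplicities of $\pi_\#T_i$ on each $\operatorname{spt}d\omega_a$.

The $i$-th entries define a bounded balanced integer multiplicity. Since $|E|<\infty$, it defines a rectifiable current $T$ of finite mass, supported in $E$. By (9.1),
$$\partial T(\omega_a)=\beta(\omega_a)\quad\text{for every arc }a.\tag{9.2}$$

**Step 4: the boundary of $T$.** By balance and Stokes' theorem, $\partial T$ vanishes near all P-points and Y-points. It is a flat 1-chain, so it also vanishes near the isolated T-points [Fe, 4.1.20]. Thus it is supported in $\Gamma$.

By the constancy theorem [Fe, 4.1.31], $\partial T$ is a constant multiple of each open arc. By (9.2), this multiple is the same as that of $\beta$. So $\partial T-\beta$ is a flat 1-chain supported on the corners, and it vanishes.

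Hence $T$ is an integral current with compact support, bounded multiplicity and $\partial T=\beta$. For every integral current $T'$ with $\partial T'=\beta$, Lemma 5.1 gives
$$\operatorname{Size}(T)\le|X|\le\operatorname{Size}(T').\qquad∎$$

The minimizer $X$ was arbitrary. So the proof also shows that every Reifenberg minimizer for $\beta$ with integer coefficients is, up to a set of zero area, the support of a size-minimizing integral current.
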